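\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\area}{\mathrm{Area}}
\newcommand{\hameo}{\mathrm{Hameo}}
\newcommand{\Gd}{G^{\mathrm{diff}}}

\newtheorem{theo}{Theorem}
\newtheorem{ques}{Question}
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}[coro]{Proposition}
\newtheorem{lemm}[coro]{Lemma}

\title{The commutator subgroup of $\mathrm{Homeo}(\bbD^2,\partial\bbD^2,\area)$,
fragmentation and Hofer's metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
The group of compactly supported area-preserving homeomorphisms of the disc has a simple commutator subgroup, for which no geometric description is known. Le Roux defined a family of normal subgroups by the growth of fragmentation norms, and its smallest non-trivial member is a natural candidate. We prove that it is strictly larger than the commutator subgroup, even after intersecting it with the Hamiltonian homeomorphisms of Oh and M\"uller that have zero Calabi invariant. We also prove that no member of Le Roux's family contains the group of Oh and M\"uller. Both results come from quasi-morphisms obtained by attaching a hyperbolic graph to each point of the disc and averaging. No Floer theory is used.
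\end{abstract}

\selectlanguage{french}
\begin{abstract}
Nous montrons qu'aucun des sous-groupes distingués définis par Le Roux à l'aide des normes de fragmentation n'est simple, et qu'aucun ne contient le groupe des homéomorphismes hamiltoniens d'Oh et M\"uller. La preuve repose sur des quasi-morphismes obtenus en associant un graphe hyperbolique à chaque point du disque.
\end{abstract}
\selectlanguage{english}

\textbf{AMS classification:} 37E30, 57S05, 20F65.

\textbf{Keywords:} simple group; area-preserving homeomorphism; fragmentation; Hofer's metric; quasi-morphism; hyperbolic graph.

\bigskip\bigskip

Let
$$G=\mathrm{Homeo}(\bbD^2,\partial\bbD^2,\area)$$
be the group of homeomorphisms of the disc that preserve the area and fix a neighbourhood of the boundary pointwise, and let $\Gd$ be its subgroup of diffeomorphisms. Fathi~\cite{Fathi} asked whether $G$ is simple. Cristofaro-Gardiner, Humili\`ere and Seyfaddini~\cite{CHS} proved that it is not. Every non-trivial normal subgroup of $G$ contains $[G,G]$, and this group is simple~\cite{CHS,CHMSS2}. By Banyaga's theorem~\cite{Banyaga}, its smooth counterpart $[\Gd,\Gd]$ is the kernel of the Calabi invariant. So Fathi's question has a successor.

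\begin{ques}[\cite{CHMSS2}]\label{q.main}
Can $[G,G]$ be characterised geometrically?
\end{ques}

There are two classical geometric sources of normal subgroups. The first is fragmentation. Let $\|g\|_\rho$ be the least number of factors needed to write $g$ as a product of elements supported in discs of area less than $\rho$. For each non-increasing positive function $\varphi$, Le Roux~\cite{LeRoux} introduced the normal subgroup
$$N_\varphi=\{g\in G:\ \|g\|_\rho=O(\varphi(\rho))\text{ as }\rho\to0\}.$$
He showed that the smallest non-trivial one is $N_{\varphi_0}$, where $\varphi_0(\rho)=1/\rho$. Thus commutators have the slowest possible growth, and one may hope that this property characterises them.

The second source is Hofer's metric, which leads to the group $\hameo$ of Oh and M\"uller~\cite{OM}. The Calabi invariant extends to this group~\cite{CHMSS1}, and we denote its kernel by $\hameo_0$. The group $\hameo$ and its relatives have been studied by means of Floer theory~\cite{CHS,CHMSS1,PS,Buhovsky}; in particular $\hameo_0$ is not simple~\cite{CHMSS2}. Their position with respect to the groups $N_\varphi$ is listed as unknown in~\cite{CHMSS2}.

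We do not answer Question~\ref{q.main}. We prove that these two constructions do not answer it either, even when they are combined.

\begin{theo}\label{t.one}
None of the groups $N_\varphi$ is simple. More precisely, the abelian group $(N_{\varphi_0}\cap\hameo_0)/[G,G]$ has the cardinality of the continuum.
\end{theo}

We also prove that having a continuous Hamiltonian puts no bound at all on fragmentation.

\begin{theo}\label{t.two}
None of the groups $N_\varphi$ contains $\hameo_0$.
\end{theo}

Here is the reason behind Theorem~\ref{t.one}. We build a homeomorphism out of pieces living at different scales. Its fragmentation norms are controlled by the largest contribution of a single scale, whereas the number of commutators needed to write it is bounded below by the \emph{sum} of the contributions of many scales. To see this we need one quasi-morphism that detects all these scales, with a defect that does not depend on their number. It must also detect diffeomorphisms of arbitrarily small Hofer norm. Such quasi-morphisms are provided by Theorem~\ref{t.qm} below. We attach to every point of the disc a hyperbolic graph of continua containing this point, we count certain patterns in this graph, and we integrate over the point. The argument does not use Floer theory, and it recovers the non-simplicity of $G$ on the way.

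Several ingredients come from earlier work. Hyperbolic graphs of actual curves, as opposed to isotopy classes, were introduced by Bowden, Hensel and Webb~\cite{BHW}. The closest work is that of Jia and Webb~\cite{JW}, who used curves with an area constraint on the sphere. Their quasi-morphisms vanish on every element supported in a small disc, whereas ours have to detect such elements. We borrow from them the argument of Lemma~\ref{l.proj}, and the idea of telling two isometries apart by changing the area threshold. Our proof of hyperbolicity is in the spirit of~\cite{HPW}, the counting is that of Fujiwara~\cite{Fujiwara,BF}, and averaging over points goes back to Ruelle and to Gambaudo and Ghys~\cite{Ruelle,GG}.

Section~\ref{s.defs} contains the definitions and the statement of Theorem~\ref{t.qm}. Theorems~\ref{t.one} and~\ref{t.two} are deduced from it in section~\ref{s.deduce}. Its proof occupies sections~\ref{s.graphs}, \ref{s.average} and~\ref{s.patterns}. Section~\ref{s.remarks} collects some remarks.

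%%%%%%%%%%%%%%%%%%%%%%%%
\section{Light diffeomorphisms and quasi-morphisms}\label{s.defs}

The area of the plane is normalised so that the unit disc $\bbD^2$ has area $1$. Elements of $G$ are extended to the plane by the identity. A \emph{round disc} is a closed euclidean disc, and $[f,g]=fgf^{-1}g^{-1}$. The group $G$ is connected for the topology of uniform convergence, by the Alexander trick.

\subsection*{The two families of subgroups}

Following~\cite{LeRoux}, we say that $g$ has \emph{size less than $\rho$} if it is conjugate in $G$ to an element supported in a round disc of area less than $\rho$. Such elements generate $G$, and $\|\cdot\|_\rho$ is the associated word norm. It is invariant under conjugation. We use two facts from~\cite[section 5]{LeRoux}: every element of $[\Gd,\Gd]$ belongs to $N_{\varphi_0}$, and every non-trivial $N_\varphi$ contains $N_{\varphi_0}$.

An element $g$ belongs to $\hameo$ if there are smooth Hamiltonians $H_n$, supported in a fixed compact subset of the open disc, such that the $H_n$ converge uniformly, their isotopies converge uniformly, and their time-one maps converge to $g$. Its Calabi invariant is the limit of those of the time-one maps (see~\cite[section 2.1]{CHMSS2}).

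\subsection*{Light diffeomorphisms}

Choose two disjoint round discs in the interior of $\bbD^2$. Fix once and for all some $\sigma_0\in[\Gd,\Gd]$ that is the identity on both of them and represents, on their complement, the Dehn twist about $\partial\bbD^2$. To get one, take a twist near $\partial\bbD^2$ and correct its Calabi invariant inside a third small disc. The \emph{copy} of $\sigma_0$ in a round disc $T$ is its conjugate by the homothety from $\bbD^2$ to $T$.

Let $\Delta\subset\bbD^2$ be a round disc and let $\tau>0$. We say that $u$ is \emph{$\tau$-light in $\Delta$} if
$$u=[v_1,\sigma]\,[v_2,\sigma]\,[v_3,\sigma],$$
where the $v_i\in\Gd$ are supported in $\Delta$, and $\sigma$ is the copy of $\sigma_0$ in a round disc $T\subset\Delta$ of area at most $\tau$.

\begin{lemm}\label{l.light}
There is a constant $c_0$ with the following property. If $u$ is $\tau$-light in $\Delta$, then $\|u\|_\rho\le c_0(1+\tau/\rho)$ for every $\rho\in(0,1]$, and $u$ is generated by a Hamiltonian supported in $\Delta$ and bounded by $c_0\tau$.
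\end{lemm}

\begin{proof}
Let $t=\area(T)$. If $\rho>t$ then $\|\sigma\|_\rho\le1$. Otherwise $\|\sigma\|_\rho\le\|\sigma_0\|_{\rho/t}=O(t/\rho)$. Rescaling multiplies the Hamiltonian of $\sigma_0$ by $t$. Finally, $u$ is a product of six conjugates of $\sigma^{\pm1}$ by diffeomorphisms supported in $\Delta$.
\end{proof}

\subsection*{The quasi-morphisms}

A function $Q:G\to\bbR$ is a \emph{quasi-morphism of defect at most $D$} if $|Q(fg)-Q(f)-Q(g)|\le D$ for all $f,g$. It is \emph{homogeneous} if its restriction to every cyclic subgroup is a morphism. In that case $Q$ is invariant under conjugation, it is additive on commuting elements, and $|Q|\le2nD$ on products of $n$ commutators.

\begin{theo}\label{t.qm}
There is a universal constant $D$ with the following property. Let $\Delta_1,\dots,\Delta_m$ be round discs in the interior of $\bbD^2$, whose areas satisfy $a_{k+1}\le a_k/2$. Let $\tau>0$, and let $S$ be a finite subset of $G$. Then there are diffeomorphisms $u_k$ that are $\tau$-light in $\Delta_k$, and a homogeneous quasi-morphism $Q:G\to\bbR$ of defect at most $D$, such that
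\begin{enumerate}
\item $Q(u_k)\ge a_k/2$ for $k=1,\dots,m$;
\item $Q$ vanishes on the elements of size less than $a_m/2$;
\item $|Q|\le D$ on $S$.
\end{enumerate}
\end{theo}

What matters is that $D$ depends neither on $m$ nor on $\tau$.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{From quasi-morphisms to normal subgroups}\label{s.deduce}

For $k\ge1$, let $\Delta_k$ be the round disc with centre $(2^{-k},0)$ and radius $2^{-k-2}$. These discs are pairwise disjoint, and $\Delta_k$ has area $a_k=4^{-k-2}$. The discs $\Delta_j$ with $j\ge k$ all lie in one round disc of area $25a_k$. In particular, an element supported in the closure of $\bigcup_{j\ge k+3}\Delta_j$ has size less than $a_k/2$.

Suppose that $u_k$ is $\tau_k$-light in $\Delta_k$, and that $n_k$ is an integer with $|n_k|\tau_k\le2^{-k}$. Then
\begin{equation}\label{e.hameo}
\prod_k u_k^{n_k}\in\hameo_0 .
\end{equation}
Indeed, by Lemma~\ref{l.light}, the $k$-th factor is generated by a Hamiltonian supported in $\Delta_k$ and bounded by $c_02^{-k}$. The sum of these Hamiltonians converges uniformly. The isotopies converge too, since the diameters of the $\Delta_k$ tend to $0$. Every partial product has zero Calabi invariant.

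\begin{proof}[Proof of Theorem~\ref{t.one}]
Choose sets $J_1,J_2,\dots$, where $J_m$ consists of $m$ consecutive positive integers and $\min J_{m+1}\ge\max J_m+3$. We define elements $g_m$ by induction. Apply Theorem~\ref{t.qm} to the discs $\Delta_k$, $k\in J_m$, with $\tau=\min_{k\in J_m}2^{-k}a_k$, and with $S$ the set of products $g_1^{\epsilon_1}\cdots g_{m-1}^{\epsilon_{m-1}}$, $\epsilon_i\in\{-1,0,1\}$. We get diffeomorphisms $u_k$ and a quasi-morphism $Q_m$. The numbers $1/a_k$ are integers, and we set
$$g_m=\prod_{k\in J_m}u_k^{1/a_k},\qquad\text{so that}\qquad Q_m(g_m)\ge\frac m2 .$$

For a sequence $\epsilon$ with values in $\{-1,0,1\}$, let $g^\epsilon=\prod_m g_m^{\epsilon_m}$. It belongs to $\hameo_0$ by~\eqref{e.hameo}. Given $\rho$, the factors with $25a_k<\rho$ form together one element of size less than $\rho$. Lemma~\ref{l.light} applied to the other factors gives
$$\|g^\epsilon\|_\rho\le1+c_0\sum_{25a_k\ge\rho}\Big(\frac1{a_k}+\frac{2^{-k}}\rho\Big)=O\Big(\frac1\rho\Big).$$
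Hence $g^\epsilon\in N_{\varphi_0}$.

Now split $g^\epsilon$ into three commuting parts: the factors before $g_m^{\epsilon_m}$, this factor, and the factors after it. The first part belongs to the set $S$ used at step $m$, and $Q_m$ vanishes on the last one. So $|Q_m(g^\epsilon)|\ge m/2-D$ whenever $\epsilon_m\ne0$. All the $Q_m$ have defect at most $D$. Therefore $g^\epsilon$ is not a product of commutators if infinitely many $\epsilon_m$ are non-zero.

It follows that two sequences of zeros and ones give distinct classes modulo $[G,G]$ as soon as they differ infinitely often. This yields continuum many classes, and $G$ itself has the cardinality of the continuum. Finally, a non-trivial $N_\varphi$ contains $N_{\varphi_0}$, so $[G,G]$ is a non-trivial proper normal subgroup of it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.two}]
Fix $\varphi$, and let $k$ range over the multiples of $3$. Choose integers $n_k$ with $n_ka_k\ge k\varphi(a_k/2)+2D$. By induction, apply Theorem~\ref{t.qm} to the single disc $\Delta_k$, with $\tau=2^{-k}/n_k$ and $S=\{\prod_{j<k}u_j^{n_j}\}$. We get $u_k$ and $Q_k$. The element $g=\prod_k u_k^{n_k}$ belongs to $\hameo_0$, and as above
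$$Q_k(g)\ge\frac{n_ka_k}2-D\ge\frac k2\,\varphi\Big(\frac{a_k}2\Big).$$
Since $Q_k$ vanishes on the elements of size less than $a_k/2$, we also have $Q_k(g)\le D\|g\|_{a_k/2}$. Thus $g\notin N_\varphi$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{The graphs of continua}\label{s.graphs}

A \emph{continuum} is a non-empty compact connected subset $K$ of the plane. Its \emph{hull} $\widehat K$ is the complement of the unbounded component of $\bbR^2\setminus K$. We set
$$h(K)=\area(\widehat K).$$
This quantity is monotone and $G$-invariant. We use two classical facts of plane topology.
\begin{itemize}
\item[--] The set $\widehat K$ has a basis of neighbourhoods made of polygonal (or smooth) discs. So $h(K)<b$ if and only if $K$ lies in the interior of such a disc of area less than $b$.
\item[--] If $\widehat K\cap\widehat{K'}$ is a single point, then the hull of $K\cup K'$ is $\widehat K\cup\widehat{K'}$ (Janiszewski's theorem).
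\end{itemize}

Fix $s>0$ and a point $x$. Let $V_x$ be the set of continua $K$ such that
$$x\in K\qquad\text{and}\qquad s<h(K)<4s.$$
Its elements are called \emph{vertices}. For $b\ge10s$, join two vertices $K,K'$ by an edge when $h(K\cup K')<b$, and let $d_b$ be the distance in the resulting graph. It is non-increasing in $b$. We write $d=d_{10s}$. Unless another distance is specified, the words adjacent, path and geodesic refer to $d$. Every $g\in G$ maps $V_x$ onto $V_{g(x)}$ and preserves all the $d_b$.

\begin{prop}\label{p.hyp}
There is a universal constant $\delta$ such that all the graphs $(V_x,d_b)$ are connected and $\delta$-hyperbolic. Moreover, every $d$-geodesic from $A$ to $B$ has $d_b$-diameter at most $d_b(A,B)+\delta$.
\end{prop}

The proof uses the criterion of Masur and Schleimer, in the form given by Bowditch~\cite[Proposition 3.1]{Bowditch}. \emph{Suppose that, in a connected graph, every two vertices $\alpha,\beta$ belong to a given connected subgraph $\cL(\alpha,\beta)$. Suppose that $\cL(\alpha,\beta)$ has diameter at most $r$ when $\alpha,\beta$ are at distance at most $1$, and that it always lies in the $r$-neighbourhood of $\cL(\alpha,\gamma)\cup\cL(\gamma,\beta)$. Then the graph is hyperbolic, and $\cL(\alpha,\beta)$ is at bounded Hausdorff distance from every geodesic from $\alpha$ to $\beta$, with constants depending only on $r$.}

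\subsection*{Lassos and gates}

A \emph{lasso} is a vertex made of a polygonal Jordan curve surrounding $x$ and a polygonal arc joining $x$ to this curve from the inside. We parametrise it as a path $\alpha:[0,1]\to\bbR^2$ that starts at $x$ and is injective on $[0,1)$. We write $\alpha_t=\alpha([0,t])$.

Choose a countable family $\cF$ of lassos with two properties. First, two distinct elements of $\cF$ have finite intersection. Second, for every vertex $K$ and every neighbourhood $U$ of $\widehat K$, some $\alpha\in\cF$ satisfies $\widehat K\subset\widehat\alpha\subset U$. Such a family is obtained by approximating the polygons with rational vertices, one after the other, in general position. Every vertex is at distance at most $1$ from $\cF$. Along any $d_b$-path, we may replace any set of vertices by such approximations and still have a $d_b$-path. In particular, the subgraph spanned by $\cF$ is isometrically embedded for every $b$.

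A \emph{gate} is a pair $(K,e)$, where $K$ is a finite connected polygonal graph containing $x$, and $e$ is a polygonal arc meeting $K$ exactly at its two ends, such that
$$h(K)\le s<h(K\cup e).$$
The complement of $\widehat K\cup e$ then has two components. The bounded one has area $h(K\cup e)-h(K)$. A \emph{lobe} of the gate is a polygonal disc $P$ that meets $\widehat K\cup e$ in a single point, lying in $K$, and such that $K\cup P$ is a vertex. It is \emph{inner} or \emph{outer} according as its interior lies in the bounded or in the unbounded component. Since $h(K\cup P)=h(K)+\area(P)$, lobes of both kinds exist.

Let $\cV(K,e)$ be the set of the vertices $K\cup P$, where $P$ is a lobe. We make three observations.
\begin{itemize}
\item[(G1)] The set $\cV(K,e)$ has diameter at most $2$. Indeed, if $P$ is inner and $P'$ is outer, then $h(K\cup P\cup P')<8s$.
\item[(G2)] We may \emph{shorten} a gate by transferring a proper initial part of $e$ to $K$. A lobe remains a lobe, so each vertex of the old gate is adjacent to a vertex of the new one.
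\item[(G3)] Let $Y$ be a finite connected polygonal graph containing $K\cup e$. Let $J\subset K$ be a connected graph containing $x$ and a point $y$ of $\partial\widehat Y$. Let $P$ be a polygonal disc of area $2s$ that meets $\widehat Y$ only at $y$. Then $P$ is a lobe, and $J\cup P$ is a vertex at distance at most $1$ from $K\cup P$.
\end{itemize}

\subsection*{Thin triangles}

Let $\alpha\ne\beta$ belong to $\cF$. A \emph{gate of $(\alpha,\beta)$} is a gate $(K,e)$ with $K=\alpha_t\cup\beta_u$, and with $e$ of the form $\alpha([t,t'])$ or $\beta([u,u'])$. Let $\Gamma(\alpha,\beta)$ be the union of $\{\alpha,\beta\}$ and of the sets $\cV(K,e)$ for all these gates. We also set $\Gamma(\alpha,\alpha)=\{\alpha\}$.

\begin{lemm}\label{l.thin}
Let $\alpha,\beta,\gamma\in\cF$.
\begin{enumerate}
\item Any two points of $\Gamma(\alpha,\beta)$ are joined by a sequence in $\Gamma(\alpha,\beta)$ whose steps have length at most $2$.
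\item If $d_b(\alpha,\beta)\le1$, then $\Gamma(\alpha,\beta)$ has $d_b$-diameter at most $6$.
\item The set $\Gamma(\alpha,\beta)$ lies in the $6$-neighbourhood of $\Gamma(\alpha,\gamma)\cup\Gamma(\gamma,\beta)$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may assume that the lassos are distinct.

1. Take fine subdivisions $0=t_0<\dots<t_m=1$ and $0=u_0<\dots<u_n=1$ containing all the times at which the two lassos meet each other or themselves. Let $K_{ij}=\alpha_{t_i}\cup\beta_{u_j}$, and let $\Omega$ be the set of pairs $(i,j)$ with $h(K_{ij})\le s$. This set is stable under decreasing $i$ or $j$. It contains $(m-1,0)$ and $(0,n-1)$, but neither $(m,0)$ nor $(0,n)$. Each edge of the grid that leaves $\Omega$ defines a gate. Conversely, after shortening, any given gate of $(\alpha,\beta)$ arises in this way from suitable subdivisions.

These edges are arranged in a staircase, in which two consecutive edges are sides of one unit square. Let $J=K_{ij}$ and $Y=K_{i+1,j+1}$ correspond to the extreme corners of such a square. The set $\partial\widehat Y$ is a union of closed edges of the graph $Y$, and each closed edge of $Y$ meets $J$. So (G3) applies to both gates with the same vertex $J\cup P$. Hence the sets $\cV$ of two consecutive gates contain points at distance at most $2$ from each other. For the gate at one end of the staircase we have $K\cup e=\alpha$, and an inner lobe gives a vertex adjacent to $\alpha$. The same holds for $\beta$ at the other end. We conclude by (G1) and (G2).

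2. A vertex given by an inner lobe lies in the hull of $\alpha\cup\beta$. So its $d_b$-distance to $\alpha$ is at most $1$. Now use (G1).

3. Consider a gate $(K,e)$ with $K=\alpha_t\cup\beta_u$. Shorten it so that the interior of $e$ misses $\gamma$, and keep the same notation. Let $v'$ be the first time at which $h(\alpha_t\cup\gamma_{v'})$ or $h(\beta_u\cup\gamma_{v'})$ exceeds $s$. By symmetry, suppose that the first one does. Take $v<v'$ so close to $v'$ that the interior of $e'=\gamma([v,v'])$ misses $\alpha\cup\beta$. With $K'=\alpha_t\cup\gamma_v$, the pair $(K',e')$ is then a gate of $(\alpha,\gamma)$, and
\begin{equation}\label{e.small}
h(\beta_u\cup\gamma_v)\le s.
\end{equation}
Let $Y=K\cup e\cup K'\cup e'$. Note that if $\partial\widehat Y$ contains an interior point of $e$ or of $e'$, then it contains the whole of this arc. There are three cases.

If $\partial\widehat Y$ meets $\alpha_t$, apply (G3) to both gates with $J=\alpha_t$. The sets $\cV(K,e)$ and $\cV(K',e')$ then contain points at distance at most $2$.

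If $\partial\widehat Y$ meets both $\beta_u$ and $\gamma_v$, attach discs $P$ and $P'$ as in (G3) to $\beta_u$ and to $\gamma_v$, disjoint from each other outside $\widehat Y$. By~\eqref{e.small}, we have $h(\beta_u\cup P\cup\gamma_v\cup P')\le5s$. So
$$K\cup P,\qquad\beta_u\cup P,\qquad\gamma_v\cup P',\qquad K'\cup P'$$
is a path of length at most $3$ from $\cV(K,e)$ to $\cV(K',e')$.

Otherwise $\partial\widehat Y$ misses $K$ or $K'$. If it misses $K$, then it misses $e$, and so it lies in $\gamma$. If it misses $K'$, then it misses $e'$; since $e$ is either part of $\beta$ or starts on $\alpha_t$, it lies in $\beta$. Thus $\widehat Y$ is contained in $\widehat\gamma$ or in $\widehat\beta$. An inner lobe of $(K,e)$ gives a vertex adjacent to $\gamma$ or to $\beta$.

In each case the statement follows from (G1) and (G2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.hyp}]
Let $\cL(\alpha,\beta)$ be the set of elements of $\cF$ at $d$-distance at most $3$ from $\Gamma(\alpha,\beta)$. It spans a connected subgraph, by item~1 of the lemma and the approximation of paths by paths in $\cF$. By items~2 and~3, the criterion applies to $(\cF,d_b)$ with a universal constant. So this graph is uniformly hyperbolic. The set $\cL(\alpha,\beta)$ does not depend on $b$. Hence a $d$-geodesic from $\alpha$ to $\beta$ stays uniformly $d_b$-close to a $d_b$-geodesic with the same ends. Both conclusions pass to $V_x$, in which $\cF$ is isometrically embedded and $1$-dense for every $b$.
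\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Counting and averaging}\label{s.average}

We use freely the Morse lemma and the local-to-global principle for quasi-geodesics in hyperbolic spaces~\cite[chapter 3]{CDP}.

\subsection*{Counting at one point}

Call a path in $V_x$ \emph{admissible} if each of its subpaths, of length $n$ say, has its ends at distance at least $n/2-2$. An admissible path from $A$ to $B$ has length at most $2d(A,B)+4$. By the Morse lemma and Proposition~\ref{p.hyp}, there is a universal constant $\kappa$ such that
\begin{equation}\label{e.diam}
\text{its $d_b$-diameter is at most }d_b(A,B)+\kappa,\quad\text{for every }b\ge10s.
\end{equation}

Continua form a Polish space for the Hausdorff metric, on which $h$ is upper semi-continuous. The intermediate vertices of a path can always be replaced by polygons with rational vertices. So $d_b(A,B)$ is a Borel function of $(x,A,B)$.

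A \emph{pattern} is a $G$-invariant analytic (that is, Souslin) set $\cP$ of triples $(x,A,B)$, with $A,B\in V_x$ and $d(A,B)\ge2$. We usually omit $x$ and speak of pairs. We say that $\cP$ is \emph{visible from $A$ to $B$} if there is a pair $(A',B')\in\cP$ such that every geodesic from $A'$ to $B'$ is a subpath, with the same orientation, of some admissible path from $A$ to $B$.

Fix a pattern $\cP$. The \emph{cost} of a sequence of vertices $A_0,\dots,A_n$ is
$$\sum_i d(A_i,A_{i+1})-\#\{i:(A_i,A_{i+1})\in\cP\}.$$
Let $c(A,B)$ be the least cost of a sequence from $A$ to $B$. The function $c$ satisfies the triangle inequality, and $d/2\le c\le d$. Set
$$f_x(A,B)=c(B,A)-c(A,B),$$
so that $|f_x|\le d$.

\begin{lemm}\label{l.count}
If $\cP$ is not visible from $A$ to $B$, then $c(A,B)=d(A,B)$. Moreover, there is a universal constant $C_0\ge1$ such that
$$|f_x(A,B)+f_x(B,C)-f_x(A,C)|\le C_0\qquad\text{for all }A,B,C\in V_x.$$
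\end{lemm}

\begin{proof}
Take a sequence of least cost, and join its consecutive terms by arbitrary geodesics. Consider a subpath of length $n$, with ends $Z,Z'$. Replacing it by a single step from $Z$ to $Z'$ destroys at most $n/2+2$ steps belonging to $\cP$. By minimality, $d(Z,Z')\ge n-(n/2+2)$. So the path is admissible, and the first assertion follows.

There is a vertex $O$ at distance at most $r$ from every admissible path joining two of the points $A,B,C$, where $r$ is universal. Cutting an optimal path at a point close to $O$ destroys at most one step belonging to $\cP$. Hence
$$c(A,B)\le c(A,O)+c(O,B)\le c(A,B)+2r+1,$$
and likewise for the five other ordered pairs. So $f_x(A,B)$ differs from $f_x(A,O)+f_x(O,B)$ by at most $2r+1$. Since $f_x$ is antisymmetric, we may take $C_0=3(2r+1)$.
\end{proof}

\subsection*{Averaging over the disc}

Let $A_x\in V_x$ be the round disc with centre $x$ and area $2s$. For $g\in G$, put $A_x^g=g(A_{g^{-1}(x)})\in V_x$, and
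$$\lambda(g)=\sup_x d(A_x,A^g_x).$$
The function $\lambda$ is subadditive, and it is at most $1$ near the identity. Since $G$ is connected, $\lambda$ is finite everywhere.

\begin{lemm}\label{l.support}
Let $g$ be supported in a round disc $U$ with $2s\le\area(U)<b$. Then $d_b(A_x,A_x^g)\le3$ for $x\in U$, and $d(A_x,A_x^g)\le2$ for $x\notin U$.
\end{lemm}

\begin{proof}
For each $x$, choose a round disc $A'_x$ of area $2s$ containing $x$, included in $U$ if $x\in U$ and disjoint from $U$ otherwise. We have $d(A_x,A'_x)\le1$. If $x\in U$, then $A'_x$ and $g(A'_{g^{-1}(x)})$ both lie in $U$. If $x\notin U$, they are equal.
\end{proof}

Define
$$F_g(x)=f_x(A_x,A^g_x),\qquad Q_0(g)=\int_{\bbD^2}F_g\,d\area .$$
The function $F_g$ is bounded by $\lambda(g)$. It is Lebesgue measurable, because each condition $c(A,B)\le n$ defines an analytic set of triples. Lemma~\ref{l.count} and the invariance of $\cP$ give, for every $x$,
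\begin{equation}\label{e.cocycle}
|F_{gg'}(x)-F_g(x)-F_{g'}(g^{-1}(x))|\le C_0 .
\end{equation}
Since $g$ preserves the area, $Q_0$ is a quasi-morphism of defect at most $C_0$. Its homogenisation
$$Q_\cP(g)=\lim_{n\to\infty}\frac{Q_0(g^n)}n$$
satisfies $|Q_\cP-Q_0|\le C_0$. So the defect of $Q_\cP$ is at most $D=4C_0$, \emph{whatever $s$ and $\cP$ are}.

We say that $\cP$ \emph{ignores} $g$ if, for every $x$, it is visible neither from $A_x$ to $A^g_x$ nor from $A_x^g$ to $A_x$. In that case $F_g=0$. If several patterns ignore $g$, so does their union.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the patterns}\label{s.patterns}

Set $\eta=1/(4C_0+2)$. Theorem~\ref{t.qm} will follow from the next proposition, which deals with one disc and is proved afterwards.

\begin{prop}\label{p.disc}
Let $\Delta$ be a round disc in the interior of $\bbD^2$, of area $a\ge20s$, and let $\tau>0$. There is a number $\ell$ such that, for every large enough $L$, one can find a pattern $\cP$ and a diffeomorphism $u$, $\tau$-light in $\Delta$, with the following properties.
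\begin{itemize}
\item[(a)] Every pair $(A,B)\in\cP$ satisfies $d(A,B)\ge L$ and $d_a(A,B)\le\ell$.
\item[(b)] The pattern $\cP$ ignores every element supported in a round disc of area at most $a/2$.
\item[(c)] We have $u=u'u''$, where $u'$ and $u''$ are supported in $\Delta$ and ignored by $\cP$.
\item[(d)] The map $u$ is the identity on an open set $E\subset\Delta$ of area at least $(1-\eta)a$. There are a constant $\mu$ and, for every $x\in E$, a vertex $Z\in V_x$ with $d(A_x,Z)\le1$, such that for every $n\ge1$:
\begin{itemize}
\item[--] a geodesic from $Z$ to $u^n(Z)$ contains $n$ non-overlapping segments whose pairs of ends, taken in order, belong to $\cP$;
\item[--] the pattern $\cP$ is not visible from $u^n(Z)$ to $Z$;
\item[--] any two points $A,B$ of an admissible path between $Z$ and $u^n(Z)$ satisfy $d(A,B)\le\mu\,(d_{a/2}(A,B)+1)$.
\end{itemize}
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.qm}]
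Take $s=a_m/20$. Apply the proposition to $\Delta_1,\dots,\Delta_m$ in this order, and give the index $k$ to the objects associated with $\Delta_k$. By (a), the pattern $\cP_k$ ignores every $g$ with $2\lambda(g)+4<L_k$. So we can choose $L_k$ so large that
\begin{itemize}
\item[--] $\cP_k$ ignores the elements of $S$, and ignores $u'_j$ and $u''_j$ for $j<k$;
\item[--] $L_k>\mu_j(\ell_k+1)$ for $j<k$.
\end{itemize}
Let $\cP=\cP_1\cup\dots\cup\cP_m$ and $Q=Q_\cP$. We have $Q_0=0$ on $S$, which gives item~3. Item~2 follows from (b), applied to all the powers of an element, and from the invariance of $Q$ under conjugation.

To prove item~1, fix $j$ and write $u=u_j$. The elements $u'_j$ and $u''_j$ are ignored by every $\cP_k$: by (b) if $k<j$, by (c) if $k=j$, and by construction if $k>j$. So~\eqref{e.cocycle} gives
$$F_{u^n}(x)\ge-2nC_0\qquad\text{for every }x.$$
For $x\notin\Delta_j$ we have $|F_{u^n}(x)|\le2$, by Lemma~\ref{l.support}.

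Now let $x\in E_j$, and let $Z$ be given by (d). We show that no $\cP_k$ is visible from $u^n(Z)$ to $Z$ when $k\ge j$. For $k=j$ this is part of (d). For $k>j$ we have $a_k\le a_j/2$, so a visible pair $(A,B)\in\cP_k$ would satisfy
$$L_k\le d(A,B)\le\mu_j\,(d_{a_k}(A,B)+1)\le\mu_j(\ell_k+1),$$
which is excluded. For $k<j$ we use two features of the construction below. The vertex $Z$ is contained in $\Delta_j$, and a pattern $\cP_k$ is never visible between two vertices contained in one round disc of area at most $a_k/2$ (see the proof of (b)).

Thus $\cP$ is not visible from $u^n(Z)$ to $Z$, and $c(u^n(Z),Z)=d(Z,u^n(Z))$. The first point of (d) gives $c(Z,u^n(Z))\le d(Z,u^n(Z))-n$. Hence $f_x(Z,u^n(Z))\ge n$, and
$$F_{u^n}(x)\ge n-2C_0-2\qquad\text{for }x\in E_j.$$
Integrating, dividing by $n$ and passing to the limit, we get
$$Q(u_j)\ge(1-\eta)a_j-2C_0\eta a_j=\frac{a_j}2.\qedhere$$
\end{proof}

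The rest of this section proves Proposition~\ref{p.disc}. The map $u$ will be a product of three long blocks $y_1y_2y_3$, which are told apart by three distances $d_b$. The pattern describes ``a block $y_1$ followed by a block $y_2$''. This occurs once in each period of $u^n$, and never when $u^n$ is read backwards.

\subsection*{Three perforated discs}

Choose concentric round discs $U_1\subset U_2\subset U_3=\Delta$, with $\area(U_1)>(1-\eta/2)a$, and numbers $b_1,b_2,b_3$ such that
$$\frac a2=b_1<\area(U_1)<b_2<\area(U_2)<b_3<\area(U_3).$$
Take $\varepsilon>0$ smaller than $s/2$, than $\eta a/2$, and than the three numbers $\area(U_j)-b_j$. By Vitali's covering theorem, there are finitely many disjoint round discs in $\Delta$, each of area less than $s/2$ and missing the circles $\partial U_j$, that cover $\Delta$ up to an area less than $\varepsilon$. We call them \emph{holes}. Choose a round disc $T$ of area at most $\tau$ in the interior of $U_1$, disjoint from the holes, and let $\sigma$ be the copy of $\sigma_0$ in $T$. We add to the list of holes the two small discs of $T$ that come from the definition of $\sigma_0$.

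Let $W_j$ be the disc $U_j$ minus the interiors of the holes. It has area less than $\varepsilon$ and more than five boundary components. Let $E$ be the union of the interiors of the holes contained in $U_1$. Its area is at least $(1-\eta)a$.

Choose $w_j\in\Gd$, supported in the interior of $W_j$, that represents a pseudo-Anosov mapping class of $W_j$. A suitable product of area-preserving Dehn twists will do. The map $\sigma$ represents a non-trivial Dehn twist of each $W_j$. Put $w'_j=\sigma w_j^{-1}\sigma^{-1}$, and
$$y_j=w_j^{M_j}(w_j')^{M_j}=[w_j^{M_j},\sigma],\qquad u=y_1y_2y_3,$$
where the exponents $M_j$ will be chosen later. The map $u$ is $\tau$-light in $\Delta$. All these maps are the identity on the holes, so they act on $V_x$ for every $x\in E$.

\begin{lemm}\label{l.proj}
For $x\in E$, the maps $w_j$ and $w'_j$ act loxodromically on $(V_x,d_{b_j})$. The repelling point of $w_j$ differs from the attracting point of $w'_j$.
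\end{lemm}

\begin{proof}
The analogous statement holds in the arc and curve graph of $W_j$. Indeed this graph is hyperbolic and pseudo-Anosov classes act loxodromically on it~\cite{MM}. The stabiliser of either endpoint of such a class is virtually cyclic, by the weak proper discontinuity proved in~\cite{BF}, so it contains no non-trivial Dehn twist. It is therefore enough to construct a coarsely Lipschitz map from $(V_x,d_{b_j})$ to this graph that is coarsely equivariant under the group generated by $w_j$ and $\sigma$.

Let $X$ be a smooth disc containing $x$ in its interior, with $s<\area(X)<b_j$ and with boundary transverse to $\partial W_j$. We claim that $\partial X\cap W_j$ contains an essential arc of $W_j$, or is an essential non-peripheral curve. Suppose that this fails. Then all the components of $\bbR^2\setminus W_j$, except at most one, miss $\partial X$ and lie on the same side of it. This is clear if $\partial X$ misses $\partial W_j$. Otherwise the arcs of $\partial X\cap W_j$ cut off half-discs along a single boundary component, and the rest of $W_j$ is connected. If the exterior of $U_j$ is among these components, then $X$ lies in the union of $W_j$ and of one hole, so $\area(X)<s$. If it is not, then all the holes of $U_j$ lie on the same side as $x$, so $\area(X)>\area(U_j)-\varepsilon>b_j$. Both are impossible, and the claim is proved.

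To a vertex $K$ we associate one essential arc or curve of $\partial X\cap W_j$, where $X$ is any disc as above containing $K$ in its interior. When one such disc lies in the interior of another, their boundaries are disjoint, so the associated points are at distance at most $1$. Two choices of $X$ for the same $K$ contain a third one in their interiors. Two vertices that are adjacent for $d_{b_j}$ admit a common choice. So our map is well defined up to distance $2$, coarsely Lipschitz and coarsely equivariant.
\end{proof}

\subsection*{The orbit of $u$}

Let $x\in E$ belong to the hole $H$. Choose a round disc $Z$ of area $2s$ with $H\subset Z\subset U_1$, depending only on $H$. Then $d(A_x,Z)\le1$. Any point of the interior of $H$ can be sent to any other by an element of $G$ supported in $H$. Such an element preserves $Z$ and commutes with $\sigma$ and the $w_j$. Since there are finitely many holes, all the constants below can be taken independent of $x\in E$.

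Write $u\,u\,u\cdots$ as an infinite word in the letters $w_j$ and $w'_j$, and let $p(i)$ be the image of $Z$ under its prefix of length $i$. The indices are thus divided into successive closed intervals, which we call blocks of types $1,2,3,1,2,3,\dots$

The six letters are loxodromic for $d_{b_1}$, because $d_{b_1}\ge d_{b_j}$. At each change of letter, the repelling point of the old letter differs from the attracting point of the new one. For $w_j$ followed by $w'_j$, this comes from Lemma~\ref{l.proj}. For two letters with indices $j<j'$, in either order, it holds because the first is supported in $U_j$ and has bounded orbits for $d_{b_{j'}}$, while the second is loxodromic for this distance. By the local-to-global principle, there is $M_0$ such that, if all the $M_j$ are at least $M_0$, the sequence $p$ is a quasi-geodesic for $d_{b_1}$, with constants independent of the $M_j$. Its steps have bounded $d$-length and $d\ge d_{b_1}$. So it is also a quasi-geodesic for $d$, again uniformly.

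By the Morse lemma there is a constant $R$, independent of the $M_j$, with the following property.
\begin{itemize}
\item[$(\star)$] Consider a finite piece of $p$ and an admissible path with the same ends. Then any points taken in order along one of them are $R$-close to points taken in the same (weak) order along the other.
\end{itemize}
This already gives the last point of (d).

By Lemma~\ref{l.proj}, the number $d_{b_j}(Z,y_j(Z))$ tends to infinity with $M_j$. Let $\Lambda_j$ be an upper bound for the sum of the $d$-lengths of the steps in a block of type $j$; it depends on $M_j$ but not on the other exponents. Set $\ell=2R+1$. We make the following choices, in this order, with all $M_j\ge M_0$:
\begin{enumerate}
\item $M_3$ such that $d_{b_3}(Z,y_3(Z))>\ell+4R+\delta$;
\item $L'>\max(\Lambda_3+2R+1,\ \kappa+3)$;
\item $M_2$ such that $d_{b_2}(Z,y_2(Z))\ge L'+2R$;
\item any $L>\max(\Lambda_2+\Lambda_3+2R,\ 2\lambda(y_2y_3)+4)$;
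\item $M_1$ such that $d(Z,y_1(Z))\ge L+2R$.
\end{enumerate}

\subsection*{The pattern}

Let $\cP$ be the set of pairs $(A,B)$, over all the points of the plane, such that some vertex $C$ on a geodesic from $A$ to $B$ satisfies
$$d(A,C)\ge L,\qquad d_{b_2}(C,B)\ge L',\qquad d_{b_3}(A,B)\le\ell .$$
This set is $G$-invariant and analytic, and it satisfies (a).

\begin{proof}[Proof of (b) and (c)]
Since $L'>\kappa+3$, inequality~\eqref{e.diam} shows that $\cP$ is not visible between two vertices at $d_{b_2}$-distance at most $3$. This applies to two vertices contained in one round disc of area less than $b_2$. By Lemma~\ref{l.support}, it also shows that $\cP$ ignores every element supported in such a disc. This proves (b), and shows that $u'=y_1$ is ignored. The map $u''=y_2y_3$ is ignored because $L>2\lambda(u'')+4$.
\end{proof}

\begin{proof}[Proof of (d)]
Take a geodesic from $Z$ to $u^n(Z)$. For each $i=0,\dots,n-1$, property $(\star)$ gives points $A,C,B$ on it that are $R$-close to
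$$u^i(Z),\qquad u^iy_1(Z),\qquad u^iy_1y_2(Z),$$
and these $3n$ points are in order. Choices~5 and~3 give $d(A,C)\ge L$ and $d_{b_2}(C,B)\ge L'$. Both $Z$ and $y_1y_2(Z)$ lie in $U_2$, so $d_{b_3}(A,B)\le2R+1=\ell$. Hence $(A,B)\in\cP$, which proves the first point.

Suppose now that $\cP$ is visible from $u^n(Z)$ to $Z$. Then there are $A,C,B$ as in the definition of $\cP$, and an admissible path from $Z$ to $u^n(Z)$ that passes through $B,C,A$ in this order. By $(\star)$, these points are $R$-close to $p(i),p(j),p(k)$ for some $i\le j\le k$.

We have $d_{b_3}(p(i),p(k))\le\ell+2R$. By $(\star)$ and Proposition~\ref{p.hyp}, the piece of $p$ between $i$ and $k$ has $d_{b_3}$-diameter at most $\ell+4R+\delta$. So, by choice~1, the interval $[i,k]$ contains no whole block of type~3.

Next, $d(p(j),p(k))\ge L-2R>\Lambda_2+\Lambda_3$. So $[j,k]$ meets some block $I$ of type~1. In particular, $j$ does not come after the end of $I$, and $k$ does not come before its beginning. The interval $[i,k]$ does not contain the block of type~3 that precedes $I$, if there is one. Therefore $[i,j]$ is contained in the union of this block and of $I$. The piece of $p$ along $I$ has $d_{b_2}$-diameter at most $1$, because $w_1$ and $w'_1$ are supported in $U_1$. Hence
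$$d_{b_2}(B,C)\le\Lambda_3+1+2R<L'.$$
This contradicts the definition of $\cP$, and completes the proof of Proposition~\ref{p.disc}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further remarks}\label{s.remarks}

\subsection*{Compact sets of generators}

Le Roux showed that, once $G$ is known not to be simple, no compact subset normally generates it. The same is true of the much smaller group $\hameo_0$, in a strong sense.

\begin{coro}
The normal subgroup of $G$ generated by countably many compact subsets never contains $\hameo_0$. For instance, some element of $\hameo_0$ is not a product of conjugates of bi-H\"older elements of $G$.
\end{coro}

\begin{proof}
Each compact subset lies in some $N_\varphi$~\cite[section 7]{LeRoux}. Countably many non-increasing functions are dominated near $0$ by a single one. Now apply Theorem~\ref{t.two}. By Ascoli's theorem, the bi-H\"older elements form a countable union of compact sets.
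\end{proof}

\subsection*{Other norms}

Theorem~\ref{t.qm} with $m=1$ gives $\|u^n\|_{a/2}\ge na/(2D)$, while the Hofer norm of $u^n$ is $O(n\tau)$. So, among the diffeomorphisms supported in a given round disc of area $a$, the norm $\|\cdot\|_{a/2}$ is unbounded on every Hofer ball centred at the identity.

We used only two properties of Hofer's norm: it is invariant under conjugation, and it tends to zero on small copies of $\sigma_0$. Given any other norm on $\Gd$ with these properties, we may take the numbers $\tau$ in section~\ref{s.deduce} small enough for the partial products to form a Cauchy sequence for that norm as well. So replacing Hofer's metric by another such norm would not help with Question~\ref{q.main}.

\subsection*{A remaining candidate}

The quasi-morphisms $Q_\cP$ are homogeneous and bounded near the identity, hence continuous (see~\cite{EPP}). So the elements outside $[G,G]$ constructed for Theorem~\ref{t.one} are not even uniform limits of products of a bounded number of commutators. The following possibility is therefore left open.

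\begin{ques}
Let $g\in G$ be a uniform limit of products of $n$ commutators, for a fixed $n$. Does $g$ belong to $[G,G]$?
\end{ques}

\end{document}
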